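\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\Z{\mathbb Z}
\newcommand\A{\mathbb A}
\newcommand\LL{\mathbb L}
\newcommand\PP{\mathbb P}
\newcommand\Gr{\mathrm{Gr}}
\newcommand\aff{\mathrm{aff}}
\newcommand\id{\mathrm{id}}
\newcommand\ev{\mathrm{ev}}
\newcommand\cd{\mathrm{cd}}
\newcommand\Hom{\mathrm{Hom}}
\newcommand\Sym{\mathrm{Sym}}
\newcommand\tF{\tilde F}
\newcommand\hh{\mathsf h}
\newcommand\st{\mathsf t}
\newcommand\cO{\mathcal O}
\newcommand\cD{\mathcal D}
\newcommand\cI{\mathcal I}
\newcommand\cJ{\mathcal J}
\newcommand\cM{\mathcal M}
\newcommand\cN{\mathcal N}
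\newcommand\cU{\mathcal U}
\newcommand\cY{\mathcal Y}
\newcommand\bX{\mathbf X}
\newcommand\Mb{\overline{\mathcal M}}

\title[Schubert polynomials in arbitrary type]{Schubert polynomials and positivity for affine Grassmannians of arbitrary type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every simple and simply connected group $G$, we represent the Schubert classes of the affine Grassmannian by explicit symmetric functions. The result holds over the integers, in cohomology and in $K$-theory, with or without torus equivariance. For $G=SL_n$ it recovers Lam's theorem on $k$-Schur functions. We then prove that the $K$-theoretic expansion coefficients and structure constants alternate in sign, confirming conjectures of Lam--Schilling--Shimozono and of Kumar. The same vanishing argument proves the positivity conjecture for the equivariant quantum $K$-theory of every flag variety $G/P$.
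\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a simple and simply connected complex group, with maximal torus $T$ and affine Grassmannian $\Gr$. Since $\Gr$ has the homotopy type of a group of based loops, its homology and cohomology are Hopf algebras in duality, and so are their $K$-theoretic and $T$-equivariant versions. Each has a Schubert basis. For $G=SL_n$, Lam \cite[Theorem 7.1]{Lam08} showed that the Schubert classes are represented by $k$-Schur functions in homology and by affine Schur functions in cohomology.

Our main theorem (Theorem~\ref{thm:main}) extends Lam's theorem to all $G$. It holds over $\Z$, in cohomology and in $K$-theory, with or without $T$. We define symmetric functions $\tF_w$ by one formula valid in every type, prove that they represent the Schubert classes, and determine the Hopf algebra which they span. The variables come in as many colors as $G$ has long roots. Some enlargement of the usual setting is needed, since the homology for $\mathrm{Spin}(4m)$ is not a graded Hopf subalgebra of the ordinary symmetric functions \cite{Lam11}.

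\medskip

Earlier extensions of Lam's theorem treat the classical groups one at a time. Lam, Schilling and Shimozono handled type $C$ \cite{LSSC} and $K$-theory in type $A$ \cite{LSSK}. Pon \cite{Pon} handled type $B$, obtained partial results in type $D$, and asked for a type-free description of the weights occurring in these constructions. Equivariant versions were found in type $A$ \cite{LS,ISY}, in type $C$ \cite{IIS}, and very recently in types $B$ and $D$ by Brahma, Ikeda and Shimozono \cite{BIS}. Their type $D$ model is no longer faithful once $T$ is forgotten. In arbitrary type, Magyar \cite{Mag} gave representatives in rational homology. Like him, we use Bott's idea \cite{Bot} of a generating variety. Ours is the quasi-minuscule Schubert variety, which Littig and Mitchell \cite{LiM} showed to generate $H_*(\Gr)$.

The construction rests on finitely many commuting \emph{Pieri elements} of the affine nilCoxeter (or $0$-Hecke) algebra. They replace Lam's sums of cyclically decreasing elements. We show that:
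\begin{itemize}
\item they are given by a closed formula in the Schubert classes of $G/B$;
\item they generate the homology of $\Gr$, in each of the theories above; and
\item all relations among them follow from those of degree at most two.
\end{itemize}
The dual of the last statement is a cancellation property involving only two sets of variables, like the one which characterizes the ring of Schur $Q$-functions \cite{Pra}.

\medskip

Lam used his theorem to carry positivity from geometry to symmetric functions. For the Pontryagin product in $K$-theory, the geometric statements were themselves conjectural, and we prove them. Every $\tF_w$ is a finite alternating combination of Schubert representatives, and the Pontryagin structure constants alternate in sign in both Schubert bases (Corollaries~\ref{cor:pos} and~\ref{cor:kumar}). This confirms conjectures from \cite{LSSK} and \cite{Kum25}.

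Kumar's conjecture is equivalent to the case $P=B$ of the positivity conjecture for the quantum $K$-theory of $G/P$ \cite{LeM,BM}, stated equivariantly in \cite[Conjecture 2.2]{BCMP1}. We prove that conjecture for all $G/P$ (Theorem~\ref{thm:qk}). Known cases include the non-equivariant minuscule case \cite{BCMP2}, Chevalley formulas \cite{LNS}, and Pieri rules in type $A$ \cite{FGLX,NNS}; see also \cite{Bra}. We use the vanishing method of Brion \cite{Bri}, in the equivariant form due to Anderson, Griffeth and Miller \cite{AGM}. The new ingredients are the geometric constructions to which we apply it.

Our formula for the Pieri elements is not cancellation-free, and we give no combinatorial rule for the positive coefficients.

\bigskip

{\bf Organisation.} Section~\ref{sec:equi} recalls the nilHecke ring and Peterson's model of the homology of $\Gr$. Section~\ref{sec:pieri} defines the Pieri elements and the symmetric functions. The main theorem is proved in Section~\ref{sec:main}, where we also specialize it to type $A$. Section~\ref{sec:pos} treats positivity, and Section~\ref{sec:final} lists what remains open.

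\section{Equivariant homology and $K$-homology of the affine Grassmannian}
\label{sec:equi}

\subsection{Affine Weyl group}
Fix opposite Borel subgroups $B,B^-$ containing $T$, and let $U^-$ be the unipotent radical of $B^-$. Let $\alpha_i$ ($i\in I$) be the simple roots of $B$, let $\theta$ be the highest root, and put $\alpha_0=-\theta$. The affine Weyl group $W_\aff=W\ltimes Q^\vee$ has simple reflections $r_i$ ($i\in I$) and $r_0=t_{\theta^\vee}r_\theta$. It acts on weights through $W$. We write $W^0$ for the set of minimal representatives of $W_\aff/W$. This set contains $xt_\lambda$ whenever $x\in W$ and $\lambda$ is regular antidominant.

\subsection{The nilHecke ring}
We treat two theories at once:
\[
\text{(H)}\quad S=H^*_T(\mathrm{pt}),\ \ [\alpha]=\alpha;\qquad\qquad
\text{(K)}\quad S=R(T),\ \ [\alpha]=1-e^{-\alpha}.
\]
We write $E_T^*$ and $E^T_*$ for the corresponding cohomology and homology. Let $F$ be the fraction field of $S$, and let $s\mapsto s^*$ be the involution of $S$ which negates weights. To \emph{forget $T$} is to apply $\otimes_S\Z$.

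The nilHecke ring $\A\subset F\rtimes W_\aff$ of Kostant and Kumar \cite{KK} is generated by $S$ and the elements $A_i=[\alpha_i]^{-1}(r_i-1)$ for $i\in I\cup\{0\}$. (Our conventions differ from those of \cite{Lam08,LSSK} by the involution $*$.) The $A_i$ satisfy the braid relations, and
\begin{equation}\label{eq:rel}
A_is=r_i(s)A_i+\frac{r_i(s)-s}{[\alpha_i]},\qquad
A_i^2=\begin{cases}0&\text{in (H)},\\-A_i&\text{in (K)}.\end{cases}
\end{equation}
The products $A_w$ ($w\in W_\aff$) form a left $S$-basis of $\A$. Hence these relations present $\A$. Let $\A_0$ be the $\Z$-span of the $A_w$, and let $\A_f$ be the $S$-span of the $A_w$ with $w\in W$. The ring $\A_f$ contains $W$ and the element
\[
A_\theta=[-\theta]^{-1}(r_\theta-1),
\]
which is $W$-conjugate to some $A_i$ with $i\in I$.

Let $\psi^w(a)$ be the coefficient of $A_w$ in $a\in F\rtimes W_\aff$. Restriction to fixed points identifies $E_T^*(G/B)$ with $\Hom_S(\A_f,S)$, viewed as a ring of functions on $W$. For $v\in W$, the function $\psi^v$ is the class of the Schubert variety $\overline{B^-vB/B}$, or in (K) of its structure sheaf.

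For $a\in\A$, put $\bar a=\sum_w\psi^w(a)A_w\in S\otimes_\Z\A_0$. In this ring the scalars are central. Directly from the definitions,
\begin{equation}\label{eq:bar}
\overline{ba}=\bar b\,\bar a\ \text{ if $b$ commutes with $S$},\qquad
\overline{wr_i}=\bar w\,(1+[w\alpha_i]A_i).
\end{equation}
The second identity is the usual subword formula \cite{Bil}. Since $1+[\alpha]A_i$ has inverse $1+[-\alpha]A_i$ in $S\otimes\A_0$, it gives
\begin{equation}\label{eq:inv}
\bar w^{\,-1}=\sum_v\psi^v(w)^*A_{v^{-1}}\qquad(w\in W_\aff).
\end{equation}

\subsection{The Peterson subalgebra}
The Schubert varieties $X_u$ of $\Gr=G((z))/G[[z]]$ are indexed by $u\in W^0$. The $T$-fixed points are the points $t_\lambda=z^{-\lambda}$ for $\lambda\in Q^\vee$. The ring $F\rtimes W_\aff$ acts on its commutative subring $F[Q^\vee]$, the translations acting by multiplication and $W$ by conjugation. Put $\xi_u=A_u\cdot1$ for $u\in W^0$, and note that $A_w\cdot1=0$ for $w\notin W^0$.

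\begin{theorem}[\cite{Pet,Lam08,LSSK}; see also \cite{ISY}]\label{thm:pet}
Localization identifies the Hopf algebra $E^T_*(\Gr)$ with
\[
\LL=\A\cdot1=\bigoplus_{u\in W^0}S\,\xi_u\subset F[Q^\vee],\qquad \Delta t_\lambda=t_\lambda\otimes t_\lambda,
\]
and $\LL$ is the centralizer of $S$ in $\A$. In \textup{(H)}, $\xi_u$ is the class of $X_u$. In \textup{(K)}, it is the class of the ideal sheaf of the boundary of $X_u$. The Schubert classes of $E_T^*(\Gr)=\Hom_S(\LL,S)$ are $\sigma^u=\psi^u|_\LL$ for $u\in W^0$.
\end{theorem}

We allow infinite sums in cohomology, and its coproduct takes values in a completed tensor product. In (H) one may instead use finite sums throughout. Write
\begin{equation}\label{eq:k}
\xi_u=\sum_{w\in W_\aff}k_u^wA_w,\qquad k_u^w=\psi^w(\xi_u)\in S.
\end{equation}
Applying both sides to $1$ shows that $k_u^w=\delta_{uw}$ for $w\in W^0$. So $b\mapsto\bar b$ embeds the algebra $\LL$ in $S\otimes\A_0$, and it remains an embedding after forgetting $T$.

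\section{Pieri elements and symmetric functions}
\label{sec:pieri}

\subsection{The variables}
Let $P_\theta\supset B$ be the parabolic subgroup whose Weyl group $W_\theta$ is the stabilizer of $\theta$. Let $W^\theta$ be the set of minimal representatives of $W/W_\theta$; it is in bijection with the long roots. For $v\in W$, we have $vr_0\in W^0$ if and only if $v\in W^\theta$. These elements, together with $\id$, index the cells of the quasi-minuscule Schubert variety $X=X_{r_\theta r_0}$. The fixed points of $X$ are the $t_\mu$ with $\mu$ in $\Phi_0=\{0\}\cup W\theta^\vee$.

For $v\in W^\theta$, define $x^v:\Phi_0\to S$ by
\[
x^v(0)=0,\qquad x^v(u\theta^\vee)=[-u\theta]\,\psi^v(u)\quad(u\in W).
\]
Applying $u=\sum_v\psi^v(u)A_v$ to $\xi_{r_0}=[-\theta]^{-1}(t_{\theta^\vee}-1)$ gives
\begin{equation}\label{eq:t}
t_\mu=1+\sum_{v\in W^\theta}x^v(\mu)\,\xi_{vr_0}\qquad(\mu\in\Phi_0).
\end{equation}
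Thus $1$ and the $x^v$ form the Schubert basis of $E^*_T(X)$. Let $c\in E_T^*(G/P_\theta)$ be the class $u\mapsto[-u\theta]$. The coefficient of $x^{v''}$ in $x^vx^{v'}$ is then the coefficient of $\psi^{v''}$ in $c\,\psi^v\psi^{v'}$.

\subsection{Pieri elements}
For $f\in E_T^*(G/B)$, put
\[
(\rho f)(u)=f(ur_\theta),\qquad \partial f=\frac{f-\rho f}{c},\qquad f^*(u)=f(u)^*.
\]
These are again classes on $G/B$. Indeed $(\partial f)(u)=-f(uA_\theta)$, while $f^*$ is the dual class in (K) and is $(-1)^mf$ for $f$ of degree $2m$ in (H). In the Borel presentation, $\rho$ and $\partial$ are the reflection and the divided difference for the root $\theta$. All three operations make sense after forgetting $T$.

\begin{definition}\label{def:pieri}
For $v\in W^\theta$, the \emph{Pieri element} $h_v\in S\otimes\A_0$ is the coefficient of $\psi^v$ in the Schubert expansion of
\begin{equation}\label{eq:kernel}
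\sum_{a,b\in W}\Bigl(\psi^a\,A_aA_0+(\partial\psi^a)\,A_a\Bigr)\,(\rho\psi^b)^*\,A_{b^{-1}}\ \in\ E_T^*(G/B)\otimes\A_0 .
\end{equation}
\end{definition}

Only the Schubert calculus of $G/B$ enters this definition. The way it splits off the finite Weyl group is similar to the coproduct formula of \cite{LLS}.

\begin{proposition}\label{prop:pieri}
We have $h_v=\bar\xi_{vr_0}$. In particular the Pieri elements commute.
\end{proposition}

\begin{proof}
By \eqref{eq:inv}, the value of \eqref{eq:kernel} at $u\in W$ is
\[
\Bigl(\bar uA_0+\frac{\bar u-\overline{ur_\theta}}{[-u\theta]}\Bigr)\,\overline{ur_\theta}^{\,-1}.
\]
Since $t_{u\theta^\vee}\,ur_\theta=ur_0$, the rules \eqref{eq:bar} give $\bar t_{u\theta^\vee}\,\overline{ur_\theta}=\bar u(1+[-u\theta]A_0)$. So the value is $(\bar t_{u\theta^\vee}-1)/[-u\theta]$. By \eqref{eq:t}, this equals $\sum_{v\in W^\theta}\psi^v(u)\bar\xi_{vr_0}$.
\end{proof}

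\begin{example}
Work in (H) and forget $T$. We have $\partial\psi^{r_i}=\langle\omega_i,\theta^\vee\rangle$, where $\omega_i$ is a fundamental weight. Hence $h_\id=A_0+\sum_{i\in I}\langle\omega_i,\theta^\vee\rangle A_i$. For $SL_2$, with $\psi=\psi^{r_1}$, the expression \eqref{eq:kernel} is
\[
(A_0+\psi A_1A_0+A_1)(1+\psi A_1)=(A_0+A_1)+\psi\,(A_1A_0+A_0A_1).
\]
\end{example}

\subsection{Symmetric functions}
Let $\Bbbk$ be $S$ or $\Z$. In the second case we forget $T$ in all the objects above. Take copies $x_1^v,x_2^v,\dots$ of the variables $x^v$, where those with a fixed subscript multiply as in the cohomology of $X$. For a finite multiset $\nu=\{v_1,\dots,v_m\}$ of elements of $W^\theta$, let $m_\nu$ be the sum of the distinct monomials $x_{i_1}^{v_1}\cdots x_{i_m}^{v_m}$ with pairwise different subscripts. The possibly infinite $\Bbbk$-linear combinations of the $m_\nu$ form a ring $\Sym_X$. It has a coproduct, obtained as usual by splitting the subscripts into two infinite sets.

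Let $\Bbbk[\hh]$ be the polynomial ring in variables $\hh_v$ ($v\in W^\theta$), each of degree one. Write $\hh_\nu$ and $h_\nu$ for the products over $\nu$. The pairing $\langle\hh_\nu,m_{\nu'}\rangle=\delta_{\nu\nu'}$ makes $\Sym_X$ the dual of $\Bbbk[\hh]$. The product of $\Bbbk[\hh]$ is dual to the coproduct of $\Sym_X$.

When $\Bbbk=S$, an element $f\in\Sym_X$ has a value at every finite sequence in $\Phi_0$, namely
\begin{equation}\label{eq:value}
f(\mu_1,\dots,\mu_m)=\langle\st_{\mu_1}\cdots\st_{\mu_m},f\rangle,
\qquad \st_\mu=1+\sum_vx^v(\mu)\,\hh_v.
\end{equation}
So the coproduct on $S[\hh]$ dual to the product of $\Sym_X$ is given by $\Delta\st_\mu=\st_\mu\otimes\st_\mu$. By \eqref{eq:t}, the matrix $(x^v(\mu))_{\mu\ne0}$ is invertible over $F$. Thus the $\st_\mu$ with $\mu\neq0$ freely generate $F[\hh]$, and $\st_0=1$.

\begin{definition}
Let $J\subset\Bbbk[\hh]$ be the ideal generated by the polynomials of degree at most two which vanish when $\hh_v=h_v$ for all $v$. Put
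\[
\Lambda_G=\Bbbk[\hh]/J,\qquad \Lambda^G=J^\perp\subset\Sym_X.
\]
\end{definition}

\begin{definition}
The \emph{affine Stanley functions} $\tF_w\in\Sym_X$, for $w\in W_\aff$, are defined by
\[
\prod_{i\ge1}\Bigl(1+\sum_{v\in W^\theta}x_i^v\,h_v\Bigr)=\sum_\nu m_\nu h_\nu=\sum_{w\in W_\aff}\tF_w\,A_w .
\]
\end{definition}

\section{Affine Grassmannian Schubert polynomials}
\label{sec:main}

We write $E^*(\Gr)$ and $E_*(\Gr)$ for the equivariant theories when $\Bbbk=S$, and for the ordinary ones when $\Bbbk=\Z$.

\begin{theorem}\label{thm:main}
Let $G$ be any simple and simply connected group. Work in \textup{(H)} or \textup{(K)}, with $\Bbbk=S$ or $\Bbbk=\Z$.
\begin{enumerate}
\item The map $\sigma^u\mapsto\tF_u$ is an isomorphism of Hopf algebras $E^*(\Gr)\to\Lambda^G$. It sends $\psi^w|_\LL$ to $\tF_w$ for every $w\in W_\aff$.
\item Let $\{g_u\}$ be the basis of $\Lambda_G$ dual to $\{\tF_u\mid u\in W^0\}$. The map $\xi_u\mapsto g_u$ is an isomorphism of Hopf algebras $E_*(\Gr)\to\Lambda_G$, and $g_{vr_0}=\hh_v$.
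\item For $\Bbbk=S$, the ring $\Lambda^G$ consists exactly of the $f\in\Sym_X$ such that
\[
f(\mu_1,\mu_2,\mu_3,\dots,\mu_m)=f(\mu_1',\mu_2',\mu_3,\dots,\mu_m)
\quad\text{whenever }\mu_1+\mu_2=\mu_1'+\mu_2'.
\]
\end{enumerate}
\end{theorem}

The theorem is a consequence of the following presentation of the Peterson subalgebra.

\begin{proposition}\label{prop:quad}
The homomorphism $\pi:S[\hh]\to\LL$ given by $\hh_v\mapsto\xi_{vr_0}$ is surjective, and its kernel is $J$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Proposition~\ref{prop:quad} gives $\Lambda_G\cong E_*(\Gr)$ for $\Bbbk=S$. By right exactness, $\pi\otimes_S\Z$ is also surjective, with kernel generated in degree at most two. Now $\LL\otimes_S\Z$ embeds in $\A_0$, and $\xi_{vr_0}$ maps to $h_v$. So this kernel is the ideal $J$ for $\Bbbk=\Z$.

By \eqref{eq:t} we have $\pi(\st_\mu)=t_\mu$, so $\pi$ respects coproducts. Hence $\Lambda_G\cong E_*(\Gr)$ is an isomorphism of Hopf algebras, and so is its transpose $E^*(\Gr)\to J^\perp$. The transpose sends $\psi^w|_\LL$ to $\sum_\nu\psi^w(\pi\hh_\nu)\,m_\nu$. By Proposition~\ref{prop:pieri}, $\psi^w(\pi\hh_\nu)$ is the coefficient of $A_w$ in $h_\nu$, so this sum is $\tF_w$. This proves (1) and (2).

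Over $F$, the map $\pi$ sends each monomial in the $\st_\mu$ to a basis element $t_\lambda$. Its kernel in degree at most two is therefore spanned by the binomials $\st_{\mu_1}\st_{\mu_2}-\st_{\mu_1'}\st_{\mu_2'}$ with $\mu_1+\mu_2=\mu_1'+\mu_2'$. These binomials generate the ideal $F\otimes_SJ$. An element of $\Sym_X$ annihilates $J$ if and only if it annihilates $F\otimes_SJ$, so (3) follows from \eqref{eq:value}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:quad}: the relations are quadratic}
The idea is to rebuild $\A$ from $S[\hh]/J$ and $\A_f$. This is possible because no defining relation of $\A$ involves $A_0$ more than twice. The expression for $A_0$ that we use goes back to Peterson; compare \cite{Kat}.

Let $W$ act on $F[\hh]$ by ring automorphisms, in the usual way on $F$ and by $w(\st_\mu)=\st_{w\mu}$. Then $\pi:F[\hh]\to F[Q^\vee]$ is $W$-equivariant, and it is injective in degree at most one. Consequently $A_v\cdot\hh_\id=\hh_v$ for $v\in W^\theta$. Also, for $i\in I$, each $A_i\cdot\hh_v$ is either $0$ or $\pm\hh_{v'}$ for some $v'$. The Leibniz rule
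\[
A_i\cdot(ab)=(A_i\cdot a)\,b+r_i(a)\,(A_i\cdot b)
\]
now shows that $\A_f$ preserves $S[\hh]$ and its filtration by degree. By Proposition~\ref{prop:pieri}, $J$ is generated by the elements of $\ker\pi$ of degree at most two. So $\A_f$ preserves $J$ as well.

In the ring $F[\hh]\rtimes W$ we have
\begin{equation}\label{eq:cross}
A_i\,b=r_i(b)\,A_i+(A_i\cdot b)\qquad(i\in I,\ b\in F[\hh]).
\end{equation}
It follows that $C=\bigoplus_{w\in W}S[\hh]A_w$ is a subring, filtered by degree in $\hh$, and that $JC=\bigoplus_{w\in W}JA_w$ is a two-sided ideal. The map $\pi$ extends to a ring homomorphism
\[
\pi:C\longrightarrow F[Q^\vee]\rtimes W=F\rtimes W_\aff
\]
which kills $JC$. The $A_w$ with $w\in W$ are linearly independent over $F[Q^\vee]$. Hence every element of $C$ of degree at most two which is killed by $\pi$ lies in $JC$.

Put $\mathsf A_0=\hh_\id\,r_\theta+A_\theta\in C$. This element has degree one, and
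\[
\pi(\mathsf A_0)=[-\theta]^{-1}\bigl((t_{\theta^\vee}-1)r_\theta+r_\theta-1\bigr)=A_0 .
\]
In an untwisted affine Weyl group, the order of $r_0r_i$ is $2$, $3$, $4$ or $\infty$. So each monomial in the relations \eqref{eq:rel} and in the braid relations contains $A_0$ at most twice. If we substitute $\mathsf A_0$ for $A_0$ in one of these relations, we obtain an element of $C$ of degree at most two killed by $\pi$. That element lies in $JC$. We therefore have a ring homomorphism
\[
\iota:\A\longrightarrow C/JC,\qquad \iota|_{\A_f}=\id,\qquad \iota(A_0)=\mathsf A_0,
\]
and $\pi\circ\iota$ is the inclusion of $\A$ in $F\rtimes W_\aff$.

The image of $\iota$ contains $\hh_\id=(\mathsf A_0-A_\theta)r_\theta$. If it contains $b\in S[\hh]/J$, then it contains $r_i(b)=r_ibr_i$, and hence $A_i\cdot b$ by \eqref{eq:cross}. So it contains every $\hh_v$, and $\iota$ is surjective. Thus $\pi:C/JC\to\A$ is an isomorphism. In particular $\pi$ is injective on $S[\hh]/J$, and $\A=\bigoplus_{w\in W}\pi(S[\hh])A_w$. Applying the last identity to $1$ gives $\LL=\pi(S[\hh])$. \qed

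\begin{remark}
The proof gives a recursion for the homology representatives. For $\Bbbk=S$ we have $g_u=A_u\cdot1$, where $A_i$ acts on $\Lambda_G$ as above for $i\in I$, and $A_0\cdot b=\hh_\id\,r_\theta(b)+A_\theta\cdot b$. For $SL_2$ in (H), the ideal $J$ is generated by $\hh_\id^2-(1-\alpha_1\hh_\id)\hh_{r_1}$.
\end{remark}

\subsection{Type $A$}
Let $G=SL_n$, with $\alpha_j=\varepsilon_j-\varepsilon_{j+1}$ for $j\in\Z/n\Z$. The Schubert variety $X_{r_{n-2}\cdots r_1r_0}\subset X$ is a projective space $\PP^{n-1}$, with fixed points $\mu_k=\varepsilon_k-\varepsilon_n$. Let $d_k=r_{k-1}r_{k-2}\cdots r_{k+1}$ be the cyclically decreasing product of the $n-1$ generators other than $r_k$. Then $t_{\mu_k}d_n=d_k$, and \eqref{eq:bar} gives
\[
\bar t_{\mu_k}=\bar d_k\,\bar d_n^{\,-1},\qquad
\bar d_k=\prod_{j=k-1,\,k-2,\,\dots,\,k+1}\bigl(1+[\varepsilon_j-\varepsilon_k]A_j\bigr).
\]
Let $\eta_j$ be the class of the $j$-th coordinate hyperplane, so that $\eta_j(\mu_k)=[\varepsilon_j-\varepsilon_k]$. For $K\subsetneq\Z/n\Z$, let $A_K$ be the cyclically decreasing product of the $A_j$ with $j\in K$. Comparing values at each $\mu_k$, we find
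\[
\Bigl(1+\sum_vx^vh_v\Bigr)\Big|_{\PP^{n-1}}=\Bigl(\sum_{K\subsetneq\Z/n\Z}A_K\prod_{j\in K}\eta_j\Bigr)\,\bar d_n^{\,-1}.
\]
When we forget $T$, each $\eta_j$ becomes the hyperplane class $x$ and $\bar d_n$ becomes $1$. The right side becomes $\sum_Kx^{|K|}A_K$.

So restricting each set of variables to $\PP^{n-1}$ is a Hopf map from $\Lambda^G$ to the ordinary symmetric functions modulo $x_i^n=0$. It takes $\tF_w$ to the affine Stanley symmetric function in (H), and to the affine stable Grothendieck polynomial in (K). Those indexed by $W^0$ form a basis \cite{Lam06,LSSK}, so the map is an isomorphism. Theorem~\ref{thm:main} thus specializes to \cite[Theorem 7.1]{Lam08} and to its $K$-theoretic version \cite[Theorem 7.17]{LSSK}.

\section{Positivity}
\label{sec:pos}

In this section we work in (K) with $\Bbbk=S$. The center of $G$ acts trivially on all the spaces we consider. We therefore replace $T$ by the adjoint torus, whose character lattice has basis $\{\alpha_i\}_{i\in I}$. Put
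\[
\cN=\Z_{\ge0}[\,e^{\alpha_i}-1\mid i\in I\,].
\]
Forgetting $T$ sends $\cN$ to $\Z_{\ge0}$. The product of the $\tF_u$ is known to have alternating signs \cite{BK}. We treat the other expansions.

\subsection{Positivity of affine Stanley functions}

\begin{theorem}\label{thm:k}
For all $u\in W^0$ and $w\in W_\aff$, we have $(-1)^{\ell(u)-\ell(w)}k_u^w\in\cN$.
\end{theorem}

For a multiset $\nu$, put $|\nu|=\sum_{v\in\nu}\ell(vr_0)$.

\begin{corollary}\label{cor:pos}
Let $w\in W_\aff$ and $u,u',y\in W^0$.
\begin{enumerate}
\item The coefficient of $m_\nu$ in $\tF_w$ lies in $(-1)^{|\nu|-\ell(w)}\cN$.
\item The coefficient of $g_y$ in $g_ug_{u'}$ lies in $(-1)^{\ell(u)+\ell(u')-\ell(y)}\cN$.
\item The function $\tF_w$ is a finite linear combination of the $\tF_u$ with $u\in W^0$, and the coefficient of $\tF_u$ lies in $(-1)^{\ell(u)-\ell(w)}\cN$.
\end{enumerate}
\end{corollary}

For $SL_n$, and after forgetting $T$, part (3) is the expansion of affine stable Grothendieck polynomials predicted in \cite[Conjecture 7.21]{LSSK}.

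\begin{proof}
We have $A_aA_b=(-1)^{\ell(a)+\ell(b)-\ell(a\circ b)}A_{a\circ b}$, where $\circ$ is the Demazure product. Part (1) follows from this and from $h_v=\sum_wk_{vr_0}^wA_w$. Part (2) follows in the same way from
\begin{equation}\label{eq:prod}
\xi_u\xi_{u'}=\sum_{w}k_u^w\,A_wA_{u'}\cdot1 .
\end{equation}
All contributions to a given $\xi_y$ in \eqref{eq:prod} have the same sign, so there is no cancellation.

For (3), Theorem~\ref{thm:main} gives $\tF_w=\sum_uk_u^w\tF_u$, so only finiteness remains. Fix $w$. For any $\lambda$, we have $w\circ t_\lambda=w't_\lambda$ for some $w'\le w$. Hence we may choose $\lambda$, far enough inside the antidominant chamber, so that $t_\lambda$ and $y=w\circ t_\lambda$ both lie in $W^0$. If $k_u^w\ne0$, then $\xi_y$ occurs in $\xi_u\xi_{t_\lambda}$, because there is no cancellation. On the other hand, \eqref{eq:prod} applied to $\xi_{t_\lambda}\xi_u$ produces only indices of length at least $\ell(u)$. Thus $\ell(u)\le\ell(y)$.
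\end{proof}

\subsection{Positivity of the product of structure sheaves}
Let $P\supset B$ be any parabolic subgroup, and let $Y=G/P$. For a minimal coset representative $u\in W$, let $Y_u=\overline{BuP/P}$. Write $\cd(u)$ for its codimension and $\cO_u$ for the class of its structure sheaf. In the small equivariant quantum $K$-theory of Givental and Lee \cite{Giv00,Lee}, write
\[
\cO_u\star\cO_v=\sum_{w,d}N_{u,v}^{w,d}\,q^d\,\cO_w,\qquad N_{u,v}^{w,d}\in R(T).
\]

\begin{theorem}\label{thm:qk}
For every $G/P$ and all $u,v,w,d$, we have
\[
(-1)^{\cd(w)+\int_dc_1(T_Y)-\cd(u)-\cd(v)}\,N_{u,v}^{w,d}\in\cN .
\]
\end{theorem}

For $B^-$-stable Schubert varieties one gets the same statement with $e^{-\alpha_i}-1$, by translating by the longest element of $W$.

\begin{corollary}\label{cor:kumar}
In $K_*^T(\Gr)$, the coefficient of $[\cO_{X_y}]$ in the Pontryagin product $[\cO_{X_u}][\cO_{X_{u'}}]$ lies in $(-1)^{\ell(u)+\ell(u')-\ell(y)}\cN$.
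\end{corollary}

\begin{proof}
This is \cite[Conjecture 1.3]{Kum25}. Using Kato's isomorphism \cite{Kat} between localizations of $K_*^T(\Gr)$ and $QK_T(G/B)$, Kumar shows that it is equivalent to \cite[Conjecture 1.10]{Kum25}; see Proposition 7.7 there. The latter is the case $P=B$ of Theorem~\ref{thm:qk}.
\end{proof}

\subsection{A vanishing criterion}
Both theorems follow from the next proposition, a variant of the arguments of \cite{Bri,AGM}. We use the Kawamata--Viehweg theorem in the following form \cite[Theorem 2.70]{KM}. Let $(Z,\Delta)$ be a proper klt pair, and let $N$ be a $\mathbb Q$-Cartier Weil divisor such that $N-\Delta$ is nef and big. Then $H^i(Z,\cO(-N))=0$ for $i<\dim Z$.

\begin{proposition}\label{prop:sign}
Let $\cY$ be a smooth Deligne--Mumford stack of pure dimension with a $T$-action, whose coarse moduli space is a separated scheme of finite type. Let $\cD\subset\cY$ be a reduced $T$-stable normal crossing divisor. Let $V$ and $M$ be finite-dimensional $T$-modules, the weights of $V$ being negative roots, and let $H\subset\PP(M)$ be a $T$-stable hyperplane. Suppose that $\pi:\cY\to V$ and $\phi:\cY\to\PP(M)$ are equivariant morphisms such that $\pi$ is proper and
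\begin{enumerate}
\item[(a)] $\phi^{-1}(H)=\cD$ as sets;
\item[(b)] $(\pi,\phi)$ is quasi-finite on a dense open substack of $\cY$.
\end{enumerate}
Then the class $\kappa=\pi_*[\cO(-\cD)]\in K_T(V)=R(T)$ lies in $(-1)^{\dim\cY-\dim V}\cN$.
\end{proposition}

\begin{proof}
Expand $\kappa$ as a power series $\sum_{\mathbf j}\kappa_{\mathbf j}\prod_i(1-e^{\alpha_i})^{j_i}$. Fix $\mathbf j$, and put $\Pi=\prod_i\PP^{j_i}$ and $L=\cO(1,\dots,1)$. Take the principal $T$-bundle on $\Pi$ for which the character $\alpha_i$ gives $\cO(-1)$ on the $i$-th factor. We denote associated bundles and classes by a subscript $\Pi$. Since $\chi\bigl(\PP^j,(1-\cO(-1))^m\,\cO(-1)\bigr)=\delta_{jm}$, we have
\[
\kappa_{\mathbf j}=\chi(\Pi,\kappa_\Pi\otimes L^{-1}).
\]

The vector bundle $V_\Pi$ is globally generated, by the hypothesis on weights. So the evaluation map $\Gamma\times\Pi\to V_\Pi$ is smooth, where $\Gamma=H^0(\Pi,V_\Pi)$. Pull back $\cY_\Pi\to V_\Pi$ along this map, and take the fiber $\cY_\gamma$ over a general $\gamma\in\Gamma$. By generic smoothness, $\cY_\gamma$ is empty or is smooth and proper of pure dimension
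\[
n=\dim\cY-\dim V+\textstyle\sum_ij_i,
\]
and $\cD$ induces a reduced normal crossing divisor $\cD_\gamma$ on it. By a dimension count, every component of $\cY_\gamma$ meets the locus where $(\pi,\phi)$ is quasi-finite. Hence $\cY_\gamma\to\PP(M)_\Pi$ is generically finite onto its image on each component. The section $\gamma$ is transverse to $\cY_\Pi\to V_\Pi$, and the map $\gamma^*$ on $K$-theory does not depend on $\gamma$. Base change gives
\[
\kappa_{\mathbf j}=\chi\bigl(\cY_\gamma,\cO(-\cD_\gamma)\otimes L^{-1}\bigr).
\]

Let $Z$ be a connected component of the coarse space of $\cY_\gamma$, and let $D\subset Z$ be the reduced image of $\cD_\gamma$. Pushforward to the coarse space is exact, and it takes $\cO(-\cD_\gamma)$ to $\cO(-D)$. By (a), the divisor $H_\Pi$ pulls back to an effective Cartier divisor $A$ on $Z$ with support $D$.

For small rational $\delta>0$, the divisor $L+\delta H_\Pi$ is ample on the projective bundle $\PP(M)_\Pi$. So $L+\delta A$ is nef and big on $Z$. Also $\Delta=D-\delta A$ has coefficients in $[0,1)$. \'Etale locally, $(Z,D)$ is the quotient of a smooth normal crossing pair by a finite group. Hence $Z$ is $\mathbb Q$-factorial and $(Z,\Delta)$ is klt \cite[Proposition 5.20]{KM}. The vanishing theorem, with $N=D+L$, shows that $\cO(-D)\otimes L^{-1}$ has cohomology only in degree $n$. Thus $(-1)^n\kappa_{\mathbf j}\ge0$.

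We have shown that $(-1)^{\dim\cY-\dim V}\kappa$ is a power series in the $e^{\alpha_i}-1$ with non-negative integer coefficients. Setting all these variables equal to $y$ gives a Laurent polynomial in $1+y$ with non-negative Taylor coefficients. A pole at $y=-1$ would make those coefficients eventually alternate in sign. So there is no pole, and the series is finite.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:k}: the thick flag variety}
We realize $\psi^w|_\LL$ as the class of an inverse image of a Schubert variety. Such inverse images are analogues of the positroid and projected Richardson varieties of \cite{KLS,HL}.

Put
\[
\cI=\{g\in G[z]\mid g(0)\in B\},\qquad \cU=\{g\in G[[z^{-1}]]\mid g(\infty)\in U^-\}.
\]
Kashiwara's thick flag scheme $\bX=G((z^{-1}))/\cI$ is the union of the $\cU$-orbits of the points $y\in W_\aff$. Let $\bX^w$ be the closure of the orbit $\cU w$, and let $C_y=\cI y$, an affine space of dimension $\ell(y)$. We need two facts.
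\begin{enumerate}
\item[(i)] The open set $\Omega_y=y\,\cU\cI/\cI$ is $T$-equivariantly isomorphic to $\cU y\times C_y$. The projection $q_y:\Omega_y\to C_y$ satisfies $q_y^{-1}(y)=\cU y$ and $\bX^w\cap\Omega_y=q_y^{-1}(\bX^w\cap C_y)$; see \cite{KaS,Kum17}.
\item[(ii)] If $\bX^w\cap C_y$ is not empty, it is a variety of codimension $\ell(w)$ in $C_y$ with rational singularities \cite[Theorem 3.1]{KuS}. The class of its structure sheaf in $K_T(C_y)=R(T)$ is $\psi^w(y)$; see \cite{KaS} and \cite[Section 3]{LSSK}.
\end{enumerate}

We realize $\Gr$ using the coordinate $\zeta=1-z$ in place of $z$. Thus $\Gr=G[\zeta^{\pm1}]/G[\zeta]$ and $G[\zeta]=G[z]$. An element $g\in G[\zeta^{\pm1}]$ lies in $G((z^{-1}))$, and it has a value $g(0)$ at $z=0$. Define
\[
p:\Gr\longrightarrow\bX,\qquad p(g)=g\,g(0)^{-1}\cI .
\]
This is unchanged when $g$ is multiplied on the right by an element of $G[z]$. It is a morphism, because $G[\zeta^{\pm1}]\to\Gr$ has local sections. It is $\cI$-equivariant, because $a(0)\in B\subset\cI$ for $a\in\cI$. Finally $1-z=-z(1-z^{-1})$, so $p$ maps the fixed point $t_\lambda=\zeta^{-\lambda}$ into the orbit $\cU t_\lambda$.

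Let $\beta:Z\to X_u$ be the Bott--Samelson resolution for a reduced word of $u$, with normal crossing boundary $\partial Z$. Inclusion--exclusion over the boundary strata gives $\beta_*[\cO(-\partial Z)]=A_u\cdot1=\xi_u$. Define
\[
f:U^-\times Z\longrightarrow\bX,\qquad f(g,b)=p(g\,\beta(b)).
\]

Let $Z'$ be $Z$ or an intersection of components of $\partial Z$. Let $a\in U^-\times Z'$, and suppose that $f(a)\in\cU y$. We claim that the restriction of $q_y\circ f$ to $U^-\times Z'$ is smooth at $a$.

Let $\mathcal B\subset G[[\zeta]]$ be the Iwahori subgroup. Then $U^-\times Z'$ is open in the smooth variety $G[[\zeta]]\times^{\mathcal B}Z'$. The group $\cI\subset G[[\zeta]]$ acts on this variety, and $f$ extends to an $\cI$-equivariant map on it. So the image of the differential of $f|_{U^-\times Z'}$ at $a$ contains $\mathrm{Lie}(\cI)\cdot f(a)$. Since $\mathrm{Lie}(\cI)+\mathrm{Lie}(\cU)=\mathfrak g((z^{-1}))$, this image and $\mathrm{Lie}(\cU)\cdot f(a)$ together span the tangent space of $\bX$. By (i), $dq_y$ is surjective and kills $\mathrm{Lie}(\cU)\cdot f(a)$. The claim follows.

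Put $Z^w=f^{-1}(\bX^w)$. By the claim, $Z^w$ is locally the inverse image of some $\bX^w\cap C_y$ under a smooth morphism, relative to which $U^-\times\partial Z$ has normal crossings. By (ii), $Z^w$ is empty or has pure codimension $\ell(w)$ and rational singularities. Moreover $[\cO_{Z^w}]\in K_T(U^-\times Z)$ restricts to $\psi^w(t_\lambda)$ at every fixed point lying over $t_\lambda\in\Gr$.

Let $\cY\to Z^w$ be a resolution which is functorial for smooth morphisms \cite[Theorem 3.36]{Kol}. It is $T$-equivariant, and it is locally pulled back from a resolution of $\bX^w\cap C_y$. Hence the inverse image $\cD$ of $U^-\times\partial Z$ is a reduced normal crossing divisor.

Identify $V=U^-$ with its Lie algebra, and let $\pi:\cY\to V$ be the projection. Since $Z^w$ has rational singularities, $\pi_*[\cO(-\cD)]$ is the pushforward to $V$ of $[\cO_{Z^w}]\cdot[\cO(-U^-\times\partial Z)]$. Restricting to $1\in V$ and localizing on $Z$, we obtain
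\[
\pi_*[\cO(-\cD)]=\psi^w\bigl(\beta_*[\cO(-\partial Z)]\bigr)=k_u^w .
\]

Embed $X_u$ in $\PP(M)$, where $M$ is its Demazure module in the basic representation. Let $H$ be the zero set of the extremal weight coordinate indexed by $u$, so that $H\cap X_u$ is the boundary of $X_u$. The composite $\phi:\cY\to Z\to\PP(M)$ satisfies (a). The map $(\pi,\phi)$ is injective away from $\cD$ and the exceptional locus, so (b) holds. Since $\dim\cY-\dim V=\ell(u)-\ell(w)$, Proposition~\ref{prop:sign} proves the theorem. \qed

\subsection{Proof of Theorem~\ref{thm:qk}: stable maps and quasimaps}
We may assume that $d$ is effective. The stack $\cM=\Mb_{0,3}(Y,d)$ of stable maps is smooth and proper of dimension $\dim Y+\int_dc_1(T_Y)$. It has a normal crossing boundary and a projective coarse space \cite{FP}. Let $Y^w=\overline{B^-wP/P}$, a variety of dimension $\cd(w)$. Let $\cJ^w$ be the class of the ideal sheaf of its boundary $\partial Y^w$. The classes $\cJ^w$ and $\cO_w$ are dual bases for the Euler characteristic pairing \cite{Bri,AGM}.

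For $0<e\le d$, let $\cD_e\subset\cM$ be the boundary divisor on which a node separates the third marked point from the other two, with degree $e$ on the side of the third. Put $\cD_\infty=\bigcup_e\cD_e$. We start from a formula of Buch and Mihalcea \cite[Section 5]{BM}, based on \cite{Giv00}:
\begin{equation}\label{eq:BM}
N_{u,v}^{w,d}=\chi_T\bigl(\cM,\ \cO(-\cD_\infty)\otimes\ev_1^*\cO_u\otimes\ev_2^*\cO_v\otimes\ev_3^*\cJ^w\bigr).
\end{equation}
We recall why it holds. In terms of the $K$-theoretic Gromov--Witten invariants $I_e$, the quantum product is defined by
\[
N_{u,v}^{w,d}=I_d(\cO_u,\cO_v,\cJ^w)-\sum_{0<e\le d}\ \sum_yN_{u,v}^{y,d-e}\,I_e(\cO_y,\cJ^w).
\]
Iterating gives an alternating sum over chains $d\ge e_1>\dots>e_m>0$. The diagonal of $Y$ has class $\sum_y\cJ^y\boxtimes\cO_y$. So the term of a chain is the Euler characteristic of $\ev_1^*\cO_u\otimes\ev_2^*\cO_v\otimes\ev_3^*\cJ^w$ on
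\[
\Mb_{0,3}(Y,d-e_1)\times_Y\Mb_{0,2}(Y,e_1-e_2)\times_Y\dots\times_Y\Mb_{0,2}(Y,e_m).
\]
This stack is $\cD_{e_1}\cap\dots\cap\cD_{e_m}$. Divisors with incomparable degrees are disjoint, so inclusion--exclusion gives \eqref{eq:BM}.

\smallskip

Let $Z_u$, $Z_v$ and $\tilde Y^w$ be Bott--Samelson resolutions of $Y_u$, $Y_v$ and $Y^w$. The classes $[\cO_{Z_u}]$, $[\cO_{Z_v}]$ and $[\cO(-\partial\tilde Y^w)]$ push forward to $\cO_u$, $\cO_v$ and $\cJ^w$. Put $V=U^-\times U^-$ and
\[
\cY=\cM\times_{Y^3}\bigl((U^-\times Z_u)\times(U^-\times Z_v)\times\tilde Y^w\bigr),
\]
where $U^-\times Z_u$ and $U^-\times Z_v$ map to $Y$ by the action. The projection $\pi:\cY\to V$ is proper and $T$-equivariant. Let $\cD\subset\cY$ be the union of the inverse images of $\cD_\infty$ and $\partial\tilde Y^w$.

The map $\ev_3$ is $G$-equivariant, so it is smooth on $\cM$ and on each boundary stratum. Hence $\cM\times_Y\tilde Y^w$ is smooth, and the boundaries of the two factors together form a normal crossing divisor on it. The map $U^-\times Z_u\to Y$ is smooth, being the restriction to an open set of the equivariant map $G\times^BZ_u\to Y$. The same holds for $Z_v$, and for each boundary component of $Z_u$ and $Z_v$. Therefore $\cY$ is smooth, $\cD$ is a reduced normal crossing divisor, and
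\[
\dim\cY-\dim V=\cd(w)+\textstyle\int_dc_1(T_Y)-\cd(u)-\cd(v).
\]
It also follows that the open substack $\cY^\circ$, on which the curve is irreducible and the three Bott--Samelson points lie in the open cells, is dense.

We can view $\cY$ as the fiber product of $V\times\cM$ and $V\times Z_u\times Z_v\times\tilde Y^w$ over $V\times Y^3$. These three are smooth and $\cY$ has the expected dimension, so the square is Tor-independent. The pushforward of $[\cO(-\partial\tilde Y^w)]$ from $V\times Z_u\times Z_v\times\tilde Y^w$ to $K_T(V\times Y^3)=K_T(Y^3)$ is $\cO_u\boxtimes\cO_v\boxtimes\cJ^w$, as one sees by restricting to $1\in V$. Base change and \eqref{eq:BM} give
\[
\pi_*[\cO(-\cD)]=N_{u,v}^{w,d}.
\]

\smallskip

It remains to construct $\phi$. Embed $Y$ in $\PP(M_0)$, where $M_0$ is an irreducible representation of the adjoint group. Let $m$ be the degree of the class $d$ in this embedding.

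A genus zero nodal curve with three marked points has a canonical contraction to $\PP^1$ which sends the marked points to $0,1,\infty$. This contraction is an isomorphism on one component $C_0$, and it collapses the trees attached to $C_0$. Using it, we obtain a morphism from $\cM$ to the space of stable maps to $\PP^1\times\PP(M_0)$ of bidegree $(1,m)$. We compose with Givental's morphism to the space of quasimaps (\cite{Giv96}; see also \cite[Lemma 2.6]{LLY}). The result is an equivariant morphism
\[
\phi:\cM\longrightarrow\PP(M),\qquad M=M_0\otimes H^0(\PP^1,\cO(m)).
\]
It sends a stable map $f$ to the vector of binary forms $\mathbf f=f|_{C_0}\cdot\prod_jl_j^{m_j}$. Here $l_j$ is a linear form vanishing at the point where the $j$-th tree is attached, and $m_j$ is the degree of $f$ on that tree.

Let $p_w$ be the extremal weight coordinate on $M_0$ indexed by $w$. Its zero set in $Y^w$ is $\partial Y^w$. Let $H\subset\PP(M)$ be the $T$-stable hyperplane
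\[
p_w\bigl(\mathbf f(\infty)\bigr)=0 .
\]
A stable map lies in $\cD_\infty$ exactly when a tree is attached at $\infty$. Such a tree has positive degree, by stability, so in this case $\mathbf f(\infty)=0$. Otherwise $\mathbf f(\infty)$ is a non-zero vector representing $\ev_3(f)$. Hence the inverse image of $H$ in $\cY$ is exactly $\cD$, which is (a).

On $\cY^\circ$, the quasimap determines the stable map. Together with the point of $V$, it then determines the three Bott--Samelson points. This gives (b), and Proposition~\ref{prop:sign} proves the theorem. \qed

\section{Further directions}
\label{sec:final}

Formula \eqref{eq:kernel} determines the coefficients of the Pieri elements in every type, and Theorem~\ref{thm:k} determines their signs. We do not know a type-free way to count them. Such a rule should extend cyclically decreasing elements in type $A$ and the powers of two found in \cite{LSSC,Pon}. Similarly, Proposition~\ref{prop:sign} expresses the structure constants through dimensions of cohomology groups, and it would be useful to have bases for these groups.

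We have not treated equivariance for loop rotation, under which the homology of $\Gr$ is no longer commutative.

\end{document}
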